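\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,margin=1.2in]{geometry}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Sharp Khintchine--Kahane inequalities]{Sharp Khintchine--Kahane inequalities and a Nash inequality for even functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kwapie\'n conjectured that the best constants in the comparison of moments of Rademacher sums are the same in every normed space as on the real line. We prove this for all pairs of even moments, and for the $p$-th and second moments for every real $p\geq4$. The main tool is a sharp Nash-type inequality for even functions. We prove it in Gauss space by a second variation argument and carry it over to the discrete cube by a nonlinear contraction.
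\end{abstract}

\maketitle

\section{Introduction}

We prove two kinds of sharp inequalities. The first compares moments of Rademacher sums with coefficients in an arbitrary normed space. The second is a functional inequality for even functions, on which the first rests. We begin with the link between them.

Let $f(x)=\|\sum_{i=1}^nx_iv_i\|$ for $x\in\{-1,1\}^n$ and let $\cE$ be the Dirichlet form of the discrete cube. The triangle inequality implies that
\begin{equation}\label{eq:energy}
\cE(f^k)\leq\frac{k^2}{2k-1}\,\E f^{2k},\qquad k\geq1.
\end{equation}
A lower bound for $\cE$ on even functions therefore yields a comparison of moments. This is the method of Kwapie\'n, Lata\l a and Oleszkiewicz \cite{LO1,KLO}, who used the Poincar\'e inequality. For $k=2$ it gives the Gaussian constant, because $x_1^2-1$ is an eigenfunction of the Ornstein--Uhlenbeck operator $L$. For $k>2$ the expected extremiser $g=|x_1|^k$ solves instead the nonlinear equation
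\begin{equation}\label{eq:EL}
Lg=kg-k(k-1)g^{1-2/k}.
\end{equation}
We show that it is a global extremiser, among even functions, of the variational problem behind \eqref{eq:EL}.

\subsection{Sharp Khintchine--Kahane inequalities}

Let $\ve_1,\ve_2,\ldots$ be independent symmetric random signs. For vectors $v_1,\ldots,v_n$ in a normed space put $S=\sum_{i=1}^n\ve_iv_i$ and $\|S\|_p=(\E\|S\|^p)^{1/p}$. Kahane \cite{Kah} proved that for $p>q>0$,
\[
\|S\|_p\leq K_{p,q}\|S\|_q,
\]
with a constant independent of $n$, the vectors and the space. Let $K_{p,q}$ be the least such constant and $C_{p,q}$ the least one for real coefficients. Write $\mu_p=\E|G|^p$ and $\gamma_p=\mu_p^{1/p}$ for a standard Gaussian variable $G$. By the central limit theorem, $K_{p,q}\geq C_{p,q}\geq\gamma_p/\gamma_q$.

Much is known about the scalar constants. The equality $C_{p,2}=\gamma_p$ goes back to Khintchine \cite{Khi} for even $p$, and Haagerup \cite{Haa} established it for all $p>2$. Nayar and Oleszkiewicz \cite{NO} proved that $C_{p,q}=\gamma_p/\gamma_q$ for even $p>q$, and the case $q=4$, $p>4$ was settled in \cite{BMNO}. Eskenazis, Nayar and Tkocz \cite{ENT} obtained the Gaussian constant for linear forms on the balls $B_r^n$, $2\leq r\leq\infty$. A recent account of the subject is given in \cite{TT}.

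Kwapie\'n conjectured that $K_{p,q}=C_{p,q}$ for all $p>q>0$. Lata\l a and Oleszkiewicz \cite{LO1} showed that $K_{2,1}=\sqrt2$, which also settles the range $q\leq1$, $p\leq2$. The same method gives $K_{4,2}=3^{1/4}$ (see \cite{KLO,Ole1}). We know of no other exact value in the literature. Oleszkiewicz \cite{Ole2} proved an asymptotic form of the conjecture for large exponents. For Gaussian sums, the corresponding statement follows from the S-inequality \cite{LO2}.

\begin{theorem}\label{thm:even}
Let $p>q\geq2$ be even integers. For all vectors $v_1,\ldots,v_n$ in a normed space,
\begin{equation}\label{eq:main}
\Big\|\sum_{i=1}^n\ve_iv_i\Big\|_p\leq\frac{\gamma_p}{\gamma_q}\Big\|\sum_{i=1}^n\ve_iv_i\Big\|_q,
\end{equation}
that is, $K_{p,q}=C_{p,q}=\gamma_p/\gamma_q$. The same holds for real $p>q\geq6$ whenever $p-q$ is an even integer.
\end{theorem}

In the classical case $q=2$, the exponent $p$ need not be an integer.

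\begin{theorem}\label{thm:real}
For every real $p\geq4$ we have $K_{p,2}=\gamma_p$.
\end{theorem}

Having all even moments at once gives the sharp subgaussian estimate in every normed space. The results also pass to the solid cube $B_\infty^n$.

\begin{corollary}\label{cor}
Let $X$ be uniformly distributed on $\{-1,1\}^n$ or on $[-1,1]^n$, and let $S=\sum_{i=1}^nX_iv_i$ satisfy $\|S\|_2=1$. Then $\|S\|_p\leq(\gamma_p/\gamma_q)\|S\|_q$ for the exponents of Theorems \ref{thm:even} and \ref{thm:real}, and for all $\lambda\geq0$,
\[
\E\cosh(\lambda\|S\|)\leq e^{\lambda^2/2}\qquad\text{and}\qquad\mathbb P(\|S\|\geq\lambda)\leq2e^{-\lambda^2/2}.
\]
\end{corollary}

Our arguments do not give the conjecture in full. In particular, they leave the following unanswered.

\begin{question}
Is $K_{p,2}=\gamma_p$ for $2<p<4$? Does \eqref{eq:main} hold for all real $p>q\geq2$?
\end{question}

\subsection{A Nash inequality for even functions}

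On $\R^n$ with the standard Gaussian measure let $\cE(g)=\E|\nabla g|^2$, for $g$ in the Gaussian Sobolev space $H^1$. On $\{-1,1\}^n$ with the uniform measure let $\cE(g)=\E|Dg|^2$, where $D_ig(x)=\frac12x_i(g(x)-g(x^i))$ and $x^i$ is $x$ with the $i$-th sign reversed. A function is even if $g(-x)=g(x)$. In both settings, even functions satisfy the improved Poincar\'e inequality
\begin{equation}\label{eq:poincare}
2\operatorname{Var}(g)\leq\cE(g),
\end{equation}
since their Hermite or Walsh expansions have no terms of degree one.

\begin{theorem}\label{thm:nash}
Let $k\geq4$ be real and $s=2-2/k$. Every even function $g$ on the discrete cube, and every even $g\in H^1$ on Gauss space, satisfies
\begin{equation}\label{eq:nash}
k\|g\|_2^2\leq\cE(g)+\frac{k(k-1)}{\gamma_{2k-2}^2}\,\|g\|_s^2.
\end{equation}
In Gauss space, equality holds for $g(x)=|x_1|^k$.
\end{theorem}

For $k=2$ and $g\geq0$, formula \eqref{eq:nash} reduces to \eqref{eq:poincare}. Slabs do not always minimise Gaussian perimeter among symmetric sets (see \cite{BJ,Hei}), so we cannot argue by symmetrisation. We study an extremiser directly. The use of its derivatives in the second variation is borrowed from the stability analysis of Gaussian variational problems \cite{CM,BJ,Hei}, and our gradient bound is of the type found by Modica \cite{Mod}. The proofs of Lemmas \ref{lm:low} and \ref{lm:iota} count zeros of sums of powers, a technique we take from \cite{ENT}.

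Section \ref{sec:kahane} derives Theorems \ref{thm:even} and \ref{thm:real} and Corollary \ref{cor} from Theorem \ref{thm:nash}. The latter is proved for Gauss space in Section \ref{sec:gauss} and for the cube in Section \ref{sec:cube}.

\section{Moment comparison in normed spaces}\label{sec:kahane}

In this section $Lg=\sum_ix_iD_ig$ and $\cE(u,w)=\E\scal{Du}{Dw}=\E uLw$. We have $D_iL=(L+1)D_i$ and $L(vw)=vLw+wLv-2\scal{Dv}{Dw}$, whence
\begin{equation}\label{eq:triple}
2\E u\scal{Dv}{Dw}=\E[uvLw+uwLv-vwLu].
\end{equation}

We may regard the normed space as real. Let $f(x)=\|\sum_ix_iv_i\|$ and $M_p=\E f^p/\mu_p$. Evaluating a norming functional of $\sum_ix_iv_i$ at $v_1,\ldots,v_n$ gives a vector $t(x)\in\R^n$ with
\begin{equation}\label{eq:t}
\scal{t(x)}{x}=f(x),\qquad|\scal{t(x)}{y}|\leq f(y)\quad\text{for all }y\in\{-1,1\}^n.
\end{equation}
Taking $y=x^i$ gives $x_iD_if(x)\leq x_it_i(x)$, so $Lf\leq f$. By the Cauchy--Schwarz inequality,
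\[
(a^k-b^k)^2\leq\frac{k^2}{2k-1}(a^{2k-1}-b^{2k-1})(a-b),\qquad a,b\geq0.
\]
Since $\cE(f^{2k-1},f)=\E f^{2k-1}Lf\leq\E f^{2k}$, this proves \eqref{eq:energy}.

\subsection{Proof of Theorem \ref{thm:even}}

The step from the fourth to the sixth moment corresponds to $k=3$, which Theorem \ref{thm:nash} does not cover. It uses the following substitute.

\begin{proposition}\label{prop:cubic}
Every even function $h\geq0$ on the discrete cube satisfies
\[
8\E h^3-3\cE(h^2,h)\leq48\,(\E h^2/3)^{3/2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:even}]
It suffices to show that
\begin{equation}\label{eq:step}
M_{2k}\leq M_{2k-2}^{k/(k-1)},\qquad k\in\{2,3\}\cup[4,\infty).
\end{equation}
For $k\geq4$, apply \eqref{eq:nash} to $g=f^k$ and use \eqref{eq:energy}. This gives
\[
\frac{k(k-1)}{2k-1}\,\E f^{2k}\leq k(k-1)\mu_{2k-2}M_{2k-2}^{k/(k-1)},
\]
which is \eqref{eq:step} because $\mu_{2k}=(2k-1)\mu_{2k-2}$. The known case $k=2$ follows in the same way from \eqref{eq:poincare}. Finally, if $f$ takes the values $c\pm d$ on an edge in direction $i$, then on that edge
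\begin{equation}\label{eq:edge}
D_i(f^4)D_i(f^2)=8c^4d^2+8c^2d^4\leq\tfrac85D_i(f^5)D_if.
\end{equation}
Hence $\cE(f^4,f^2)\leq\frac85\E f^6$, and Proposition \ref{prop:cubic} with $h=f^2$ gives $M_6\leq M_4^{3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cubic}]
Let $F(h)$ be the left-hand side, and let $h$ maximise $F(h)/(\E h^2)^{3/2}$ among nonzero even functions $h\geq0$. The maximum is positive, as $F(1)=8$. With $\Gamma=|Dh|^2$, the $L_2$-gradient of $F$ at $h$ is $24h^2-12hLh+6\Gamma$.

If $h$ had a zero, it would have a zero $x$ with $\Gamma(x)>0$. Raising $h$ at $\pm x$ would then increase $F$ to first order and $\E h^2$ only to second order. Thus $h>0$, and the gradient is a positive multiple of $h$. We rescale $h$ so that it equals $48h$. Then $F(h)=16\E h^2$ and
\begin{equation}\label{eq:ELcubic}
Lh=2h-4+P,\qquad P=\frac{\Gamma}{2h}.
\end{equation}
We have to show that $\E h^2\geq3$.

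Write $h_i=D_ih$ and $h_{ij}=D_iD_jh$. Repeated use of \eqref{eq:triple} gives
\begin{align*}
\sum_{i,j}\E h_{ij}h_ih_j&=\tfrac12\E\Gamma Lh,\\
\sum_{i,j}\E h\,h_{ij}^2&=\E\big[h\scal{Dh}{DLh}-h\Gamma-\tfrac12\Gamma Lh\big]=\E\big[h(Lh)^2-h\Gamma-\tfrac32\Gamma Lh\big].
\end{align*}
Therefore
\[
0\leq\sum_{i,j}\E h\Big(h_{ij}-\frac{h_ih_j}{2h}\Big)^2=\E h\big[(Lh-4P)Lh-2hP+P^2\big].
\]
By \eqref{eq:ELcubic}, $Lh-4P=2h-4-3P$. Moreover $\E h^2Lh=4\E h^2P$ by \eqref{eq:triple}, $\E hLh=2\E hP$, and $\E hPLh=\E hP(2h-4+P)$. After these substitutions the inequality reads $\E hP^2\leq2\E hP$. Put $m=\E h$. Since $(\E hP)^2\leq m\,\E hP^2$, we get $\cE(h)=2\E hP\leq4m$.

Averaging \eqref{eq:ELcubic} gives $m\leq2$. Averaging it against $h$ gives $\cE(h)=4\E h^2-8m$. Combining this identity with \eqref{eq:poincare} and with $\cE(h)\leq4m$, we find
\[
m(4-m)\leq\E h^2\leq3m.
\]
Hence $1\leq m\leq2$, and so $\E h^2\geq m(4-m)\geq3$.
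\end{proof}

\subsection{Proof of Theorem \ref{thm:real}}

H\"older's inequality between consecutive even moments loses a few per cent. We shall apply it only to the excess of $f$ over a linear form, and pay for the loss with a stability estimate. For a summable sequence $a$ of Euclidean norm $|a|\leq1$, put
\[
\Lambda_p=\frac{\E|\sum_ia_i\ve_i|^p}{\mu_p},\qquad\delta=1-|a|^2,\qquad\kappa_j=\sum_ia_i^j,\qquad\Delta=\tfrac23\delta+\kappa_4-\tfrac12\kappa_6.
\]
Note that $\kappa_6\leq\kappa_4$.

\begin{proposition}\label{prop:stab}
Suppose that $\E f^2=1$ and $M_4\geq\frac{25}{27}$. There is $a\in\R^n$ with $|\scal{a}{\cdot}|\leq f$ on the cube, and hence $|a|\leq1$, such that
\[
1-M_4\geq\tfrac29\Delta(a)\qquad\text{and}\qquad1-M_6\geq0.79\,\Delta(a).
\]
\end{proposition}

\begin{lemma}\label{lm:scalar}
Let $|a|\leq1$ and $\rho=\frac23(\kappa_4-\frac{14}{15}\kappa_6)$.
\begin{itemize}
\item[(i)] For integers $j\geq1$ we have $1-\Lambda_{2j}\leq j\delta+\frac13j(j-1)\kappa_4$.
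\item[(ii)] For $r\in\{4,6\}$ and $\theta\in[0,1]$ we have $\Lambda_{r+2\theta}\leq(1-\theta)\Lambda_r+\theta(\Lambda_{r+2}+\rho)$.
\end{itemize}
\end{lemma}

Before proving these statements, we deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $\E f^2=1$. We want $M_p\leq1$. By \eqref{eq:step} we may assume that $p=r+2\theta$ with $r\in\{4,6\}$ and $\theta\in[0,1]$, and we know that $M_8\leq M_6\leq M_4\leq1$.

Let $\ell=\scal{a}{\cdot}$ satisfy $|\ell|\leq f$. With $\chi(p)=\log(\mu_p/p)$,
\[
M_p-\Lambda_p=e^{-\chi(p)}\,\E\int_{|\ell|}^fu^{p-1}\,\dd u,
\]
and the last expectation is log-convex in $p$. Put $z=p-r-1\in[-1,1]$. Then
\[
\chi''(p)=\frac1{p^2}+\sum_{j\geq0}\frac1{(p+1+2j)^2}\leq\frac1{p^2}+\frac1{2p}\leq0.15-0.038z,
\]
where by convexity the last bound needs checking only at $z=\pm1$. Integrating twice, the chord of $\chi$ over $[r,r+2]$ exceeds $\chi$ by at most $(1-z^2)(0.075-\frac{0.038}6z)<0.076<\log1.08$. By the AM--GM inequality,
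\begin{equation}\label{eq:excess}
M_p-\Lambda_p\leq1.08\big[(1-\theta)(M_r-\Lambda_r)+\theta(M_{r+2}-\Lambda_{r+2})\big].
\end{equation}

If $M_r\leq\frac{25}{27}=1/1.08$, take $a=0$ and we are done. Otherwise take $a$ from Proposition \ref{prop:stab}. When $r=6$ we also have
\[
1-M_8\geq1-M_6^{4/3}\geq1.3(1-M_6)\geq\Delta,
\]
since $1-u^{4/3}\geq1.3(1-u)$ on $[\frac{25}{27},1]$ by concavity. By \eqref{eq:excess} and Lemma \ref{lm:scalar}(ii),
\[
M_p-1\leq(1-\theta)T_r+\theta(T_{r+2}+\rho),\qquad T_j=0.08(1-\Lambda_j)-1.08(1-M_j).
\]
Lemma \ref{lm:scalar}(i) gives
\[
0.08(1-\Lambda_4)\leq0.24\Delta,\qquad0.08(1-\Lambda_6)+\rho\leq0.83\Delta,\qquad0.08(1-\Lambda_8)+\rho\leq\Delta.
\]
As $1.08\cdot\frac29=0.24$ and $1.08\cdot0.79>0.83$, we get $T_4\leq0$ and $T_6\leq T_6+\rho\leq0$. When $r=6$ we also get $T_8+\rho\leq0$. Hence $M_p\leq1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:scalar}]
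Let $a^{(i)}$ be obtained from $a$ by replacing the entry $a_i$ with the entries $2^{-j}a_i$, $j\geq1$. This replaces $\ve_i$ with a variable $U$ uniform on $[-1,1]$. We have $|a^{(i)}|^2=|a|^2-\frac23a_i^2$ and $\kappa_4(a^{(i)})=\kappa_4-\frac{14}{15}a_i^4$. The formula $\E\ve_i\phi(b+a_i\ve_i)=a_i\E\phi'(b+a_iU)$ with $\phi(u)=u|u|^p$ yields the identity
\begin{equation}\label{eq:bias}
\Lambda_{p+2}(a)=\sum_ia_i^2\Lambda_p(a^{(i)}),
\end{equation}
which we take from \cite[Lemma 4]{BMNO}. Since $|a^{(i)}|^{2j}\geq|a|^{2j}-\frac23ja_i^2$, induction gives $\Lambda_{2j}\geq|a|^{2j}-\frac13j(j-1)\kappa_4$, and (i) follows.

Haagerup's theorem \cite{Haa} states that $\Lambda_p\leq|a|^p$ for $p\geq2$. As $\Lambda_4=|a|^4-\frac23\kappa_4$, it implies (ii) for $r=2$ with $\frac23\kappa_4$ in place of $\rho$. Because $\frac23\sum_ia_i^2\kappa_4(a^{(i)})\leq\rho\leq\frac23\kappa_4$, identity \eqref{eq:bias} then gives (ii) for $r=4$, and in turn for $r=6$.
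\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
With $t=t(x)$ as in \eqref{eq:t}, let
\[
Q=\sum_it_i^2\min\{t_i^2,\tfrac23f^2\},\qquad R=\sum_it_i^4(f^2-2t_i^2)_+.
\]
We first prove that
\begin{equation}\label{eq:refined}
\tfrac54\cE(f^2)\leq\E[f^4+2f^2|t|^2-3Q],\qquad\tfrac58\cE(f^4,f^2)\leq\E[f^6-5R].
\end{equation}
Fix $i$ and $x$ with $f(x)>0$, and put $u=x_it_i/f$ and $w=x_iD_if/f$. Then \eqref{eq:t} with $y=x^i$ says that $w\leq u\leq1-w$. We claim that
\begin{align}
u+2u^2-3u^2\min\{u^2,\tfrac23\}&\geq\phi(w):=w+2w^2-3w^4,\label{eq:two4}\\
u-5u^4(1-2u^2)_+&\geq w-5w^4+10w_+^6.\label{eq:two6}
\end{align}
Both right-hand sides increase on $(-\infty,0]$, which settles the case $u\leq0$. The left-hand side of \eqref{eq:two6} increases on $[0,\infty)$, because $5(4u^3-12u^5)<1$ there. So if $w\leq0\leq u$, both left-hand sides are nonnegative and both right-hand sides are nonpositive. If $0\leq w\leq\frac12$, the same monotonicity gives \eqref{eq:two6}. In this case $\phi(u)\geq\phi(w)$, since $\phi$ is unimodal on $[0,1]$ and $\phi(1-w)-\phi(w)=6w(1-w)(1-2w)\geq0$. This gives \eqref{eq:two4}.

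Multiply \eqref{eq:two4} by $f^4$ and \eqref{eq:two6} by $f^6$. The resulting inequalities in $f$, $x_it_i$ and $x_iD_if$ hold trivially where $f=0$. On an edge where $f$ takes the values $c\pm d$, their right-hand sides have averages $5c^2d^2=\frac54(D_i(f^2))^2$ and $5c^4d^2+5c^2d^4+d^6$. Summing over $i$ and using \eqref{eq:t} and \eqref{eq:edge}, we obtain \eqref{eq:refined}.

Inserting \eqref{eq:refined} into \eqref{eq:poincare} and Proposition \ref{prop:cubic} gives
\begin{equation}\label{eq:deficits}
1-M_4\geq\tfrac23\E\big[\tfrac23f^2\delta(t)+Q\big],\qquad M_6\leq M_4^{3/2}-\tfrac12\E R.
\end{equation}
Let $W=\min\{f^2,1+\frac12f^2\}$. We have, pointwise,
\begin{equation}\label{eq:weights}
\tfrac23f^2\delta(t)+Q\geq\min\{f^2,1\}\Delta(t),\qquad\tfrac23f^2\delta(t)+Q+\tfrac12R\geq W\Delta(t).
\end{equation}
Indeed, $|t|\leq1$ by \eqref{eq:t}, and we compare term by term. If $t_i^2\geq\frac23f^2$, the $i$-th term of $Q$ is at least $f^2(t_i^4-\frac12t_i^6)$. Otherwise it equals $t_i^4$, and the $i$-th term of $Q+\frac12R$ is at least $t_i^4(1+\frac12f^2-t_i^2)$. It remains to note that $1+\frac12f^2-\tau\geq W(1-\frac12\tau)$ for $\tau=0$ and $\tau=1$, hence for all $\tau\in[0,1]$.

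Let $a$ minimise $\Delta$ among the vectors $t(x)$. We have $\min\{f^2,1\}\geq\frac23f^2-\frac19f^4$ and $W\geq f^2-\frac1{16}f^4$. Since $\E f^4\leq3$, these weights have means at least $\frac13$ and $\frac{13}{16}$. The first assertion now follows from \eqref{eq:deficits} and \eqref{eq:weights}. For the second, concavity gives $1-u^{3/2}\geq1.47(1-u)$ on $[\frac{25}{27},1]$, so
\[
1-M_6\geq0.98\,\E\big[\tfrac23f^2\delta(t)+Q+\tfrac12R\big]\geq0.98\cdot\tfrac{13}{16}\,\Delta(a)\geq0.79\,\Delta(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A uniform variable on $[-1,1]$ has the law of $\sum_{j\geq1}2^{-j}\ve_j$, so the moment bounds pass to the solid cube by a limit. The bound on $\E\cosh(\lambda\|S\|)$ follows by expanding in a power series, and the tail bound by Markov's inequality.
\end{proof}

\section{The Nash inequality in Gauss space}\label{sec:gauss}

From now on $L=-\sum_i\partial_i^2+\scal{x}{\nabla}$. Fix $k\geq4$ and put $s=2-2/k$ and $q=2k-2$. Let $C$ be the supremum of $(k\|g\|_2^2-\cE(g))/\|g\|_s^2$ over nonzero even $g\in H^1$. Constants show that $C\geq k$.

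The embedding $H^1\subset L_2$ is compact. Hence $\|g\|_2^2\leq\frac1{2k}\cE(g)+c\|g\|_s^2$ for some $c$, normalised maximising sequences are bounded in $H^1$, and a maximiser $g$ exists. Replacing it with $|g|$, we take $g\geq0$. We rescale it so that $C\|g\|_s^{2-s}=k(k-1)$, and then its Euler--Lagrange equation is \eqref{eq:EL}. Put
\[
f=g^{1/k},\qquad\Omega=\{g>0\},\qquad m_r=\E f^r.
\]
Then $C=k(k-1)m_q^{-2/q}$, so our goal is to prove that
\begin{equation}\label{eq:goal}
m_q\geq\mu_q.
\end{equation}
The equation will show that $\E f^{q-2}\scal xe^2\leq m_q$ for every unit vector $e$. The second variation will give the reverse inequality for some $e$. Equality then determines $m_q$.

\subsection{Properties of the extremiser}

The right-hand side of \eqref{eq:EL} is a locally H\"older function of $g$ of linear growth. By interior elliptic regularity, $g$ is of class $C^2$ on $\R^n$ and smooth on $\Omega$. Being nonnegative, it satisfies $|\nabla g|^2\leq c_Rg$ on each ball $\{|x|\leq2R\}$.

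Let $\eta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The cut-off functions $\zeta=\eta(|x|/R)(1-\eta(g/\epsilon))$ are even and compactly supported in $\Omega$. On $\{\epsilon<g<2\epsilon,\ |x|\leq2R\}$ we have $|\nabla g|^4/\epsilon^2\leq4c_R^2$, and the measure of this set tends to $0$ with $\epsilon$. So along a suitable sequence with $R\to\infty$ and $\epsilon\to0$,
\begin{equation}\label{eq:cutoff}
\zeta\to\mathbf 1_\Omega\qquad\text{and}\qquad\E(1+|x|^2)|\nabla g|^2|\nabla\zeta|^2\to0.
\end{equation}

\begin{lemma}\label{lm:lip}
The function $f$ is $1$-Lipschitz. Moreover, if $\psi\in C^1[0,\infty)$, $\psi(0)=\psi'(0)=0$ and $\psi'$ has polynomial growth, then
\begin{equation}\label{eq:stein}
\E[f\psi(f)-\psi'(f)]=\E\Big[\Big((k-1)\frac{\psi(f)}f-\psi'(f)\Big)(1-|\nabla f|^2)\mathbf 1_\Omega\Big].
\end{equation}
\end{lemma}

\begin{proof}
On $\Omega$, equation \eqref{eq:EL} becomes
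\begin{equation}\label{eq:ELf}
Lf=f-(k-1)\frac{1-|\nabla f|^2}{f}.
\end{equation}
Let $e$ be a unit vector and $w=\partial_ef$. Since $\partial_eL=(L+1)\partial_e$,
\[
Lw-\frac qf\scal{\nabla f}{\nabla w}=\frac{k-1}{f^2}(1-|\nabla f|^2)w.
\]
Put $u=(w-1)_+$ and integrate against $f^qu\zeta^2$. We get
\[
(k-1)\E f^{q-2}(|\nabla f|^2-1)wu\zeta^2=-\E f^q\scal{\nabla u}{\nabla(u\zeta^2)}\leq\E f^qu^2|\nabla\zeta|^2.
\]
As $f^qu^2\leq|\nabla g|^2$, the right-hand side tends to $0$ by \eqref{eq:cutoff}. The function $(|\nabla f|^2-1)wu$ is nonnegative, and positive where $u>0$. By Fatou's lemma $u=0$. Thus $|\nabla f|\leq1$ on $\Omega$. Since $f$ is continuous and vanishes elsewhere, it is $1$-Lipschitz.

It follows that $|\nabla\zeta|\leq c(1+1/f)$ uniformly, while $\nabla\zeta\to0$ pointwise on $\Omega$. Integrating \eqref{eq:ELf} against $\psi(f)\zeta$ and using dominated convergence gives \eqref{eq:stein}.
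\end{proof}

In particular, taking $\psi(u)=u^{r+1}$ with $r\geq2$,
\begin{equation}\label{eq:rec}
m_{r+2}=(r+1)m_r+(k-2-r)\nu_r,\qquad\nu_r:=\E f^r(1-|\nabla f|^2)\geq0.
\end{equation}

\begin{lemma}\label{lm:low}
For $2\leq r<4$ we have $m_r\geq\mu_r$.
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, $m_4\geq3m_2$. By \eqref{eq:poincare} for $f^2$, $m_4\leq m_2^2+2m_2$. Hence $m_2\geq1$. For $2<r<4$ let
\[
\psi(u)=e^{u^2/2}\int_0^u(\mu_rv^2-v^r)e^{-v^2/2}\,\dd v.
\]
The integrand changes sign once and has integral $0$ over $(0,\infty)$. So $\psi>0$ on $(0,\infty)$ and $\psi(u)=O(u^{r-1})$ at infinity. Also $u\psi-\psi'=u^r-\mu_ru^2$.

For $c>0$, the function $(\psi-cu^3)e^{-u^2/2}$ vanishes at $0$ and at $\infty$. Its derivative $((\mu_r-3c)u^2-u^r+cu^4)e^{-u^2/2}$ has at most two positive zeros. By Rolle's theorem, $\psi(u)/u^3$ takes the value $c$ at most once. This ratio tends to $0$ at infinity, so it is decreasing, and $u\psi'\leq3\psi\leq(k-1)\psi$. Now \eqref{eq:stein} gives $m_r\geq\mu_rm_2\geq\mu_r$.
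\end{proof}

\subsection{The second variation}

\begin{lemma}\label{lm:second}
If $g$ is not constant, there is a unit vector $e$ with $\E f^{q-2}\scal xe^2\geq m_q$.
\end{lemma}

\begin{proof}
Let $\phi$ be smooth, even and compactly supported in $\Omega$. Expanding the inequality $k\|g+\tau\phi\|_2^2-\cE(g+\tau\phi)\leq C\|g+\tau\phi\|_s^2$ to second order in $\tau$ gives
\begin{equation}\label{eq:second}
\E[|\nabla\phi|^2+V\phi^2]\geq-\frac q{m_q}(\E f^{k-2}\phi)^2,\qquad V=\frac{(k-1)(k-2)}{f^2}-k.
\end{equation}
Differentiating \eqref{eq:EL} shows that $(L+V)\partial_jg=-\partial_jg$ on $\Omega$. So for $\phi=\xi\,\partial_jg$, with $\xi$ smooth, odd and compactly supported in $\Omega$, the left-hand side of \eqref{eq:second} equals $\E(\partial_jg)^2(|\nabla\xi|^2-\xi^2)$. Take $\xi=\zeta x_i$, pass to the limit using \eqref{eq:cutoff}, and sum over $i$ and $j$. With $\omega=|x|^2-n$ and $A_{ji}=\E f^{q-1}x_i\partial_jf$, we obtain
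\begin{equation}\label{eq:summed}
\E\omega|\nabla g|^2\leq\frac{qk^2}{m_q}\|A\|_{HS}^2.
\end{equation}

To compute the left-hand side, integrate \eqref{eq:EL} against $\scal x{\nabla g}$ and against $\omega g$, using the identity $\E\scal x{\nabla u}=\E\omega u$. With $Z=\E\omega(g^2-kf^q)$, the results are
\[
2\cE(g)+\E\omega|\nabla g|^2=kZ,\qquad\E\omega|\nabla g|^2=(k-1)Z.
\]
There are no boundary terms, since $g\in C^2$ and both $g$ and $\nabla g$ grow polynomially. Hence $\E\omega|\nabla g|^2=q\,\cE(g)=qk^2I$, where $I=\E f^q|\nabla f|^2>0$. So \eqref{eq:summed} says that $m_qI\leq\|A\|_{HS}^2$.

On the other hand, with $\lambda=\max_{|e|=1}\E f^{q-2}\scal xe^2$,
\[
\|A\|_{HS}^2=\E f^{q-1}\scal{\nabla f}{Ax}\leq\big(I\cdot\E f^{q-2}|Ax|^2\big)^{1/2}\leq(I\lambda)^{1/2}\|A\|_{HS}.
\]
Thus $\|A\|_{HS}^2\leq\lambda I$, and $\lambda\geq m_q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nash} in Gauss space}

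If $g$ is constant, then $f^2=q/2$ by \eqref{eq:EL}. Averaging the bound $|u|^q\leq(\sqrt q/\mathrm e)^q\cdot2\cosh(\sqrt q\,u)$ gives $\mu_q\leq2(q/\mathrm e)^{q/2}$. As $q\geq6$, this is at most $(q/2)^{q/2}=m_q$, and \eqref{eq:goal} holds.

Otherwise, take $e$ from Lemma \ref{lm:second} and put $d_r=m_r-\E f^{r-2}\scal xe^2$ for $r\geq2$, with $f^0=1$. Then $d_q\leq0$. Integration by parts and the AM--GM inequality give
\[
\E f^r\scal xe^2=m_r+r\E f^{r-1}\scal xe\,\partial_ef\leq m_r+\frac r2\big[(m_r-d_r)+(m_r-\nu_r)\big].
\]
Together with \eqref{eq:rec}, this yields
\begin{equation}\label{eq:drec}
d_{r+2}\geq\frac r2\,d_r+\frac{q-2-r}2\,\nu_r.
\end{equation}
Choose $r_0\in[2,4)$ such that $q-r_0$ is an even integer. By H\"older's inequality and Lemma \ref{lm:low},
\[
d_{r_0}\geq m_{r_0}-m_{r_0}^{1-2/r_0}\mu_{r_0}^{2/r_0}\geq0.
\]
Apply \eqref{eq:drec} for $r=r_0,r_0+2,\ldots,q-2$. All its terms are nonnegative, and $q-2-r_0>0$. Since $d_q\leq0$, we must have $d_{r_0}=0$ and $\nu_{r_0}=0$. The first equality forces $m_{r_0}=\mu_{r_0}$. The second forces $|\nabla f|=1$ on $\Omega$, so every $\nu_r$ vanishes. Now \eqref{eq:rec} is the recursion for Gaussian moments, and $m_q=\mu_q$. This proves \eqref{eq:goal}.

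Finally, for $g=|x_1|^k$ both sides of \eqref{eq:nash} equal $k(2k-1)\mu_q$.\hfill$\Box$

\section{The Nash inequality on the discrete cube}\label{sec:cube}

We replace the signs by Gaussian variables one at a time, by means of the following map. Norms and energies are taken with respect to the uniform measure on $\{-1,1\}$ and the Gaussian measure on $\R$.

\begin{lemma}\label{lm:iota}
There is a map $J$ from nonnegative functions on $\{-1,1\}$ to nonnegative polynomials on $\R$ of degree at most two which commutes with reflection of the variable and satisfies
\begin{itemize}
\item[(i)] $\|Ju\|_2=\|u\|_2$ and $\cE(Ju)=\cE(u)$;
\item[(ii)] $\|Ju-Jv\|_2\leq\|u-v\|_2$;
\item[(iii)] $\|Ju\|_s\leq\|u\|_s$ for $\frac32\leq s\leq2$.
\end{itemize}
\end{lemma}

\begin{proof}
We make $J$ positively homogeneous, so it suffices to define it for $u(\ve)=\cos\alpha+\ve\sin\alpha$ with $|\alpha|\leq\pi/4$. For $y\geq0$ let
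\[
N=1+6y+3y^2,\qquad b=\frac{4y(1+y)}N,\qquad\text{so that}\qquad\frac{\dd b}{\dd y}=\frac{4(1+2y+3y^2)}{N^2}.
\]
Since $b(0.3)>\frac12$, there is a unique $y\in[0,0.3]$ with $b=\sin^2\alpha$. Put $\beta=\operatorname{sgn}(\alpha)\sqrt y$ and
\[
Ju(x)=\frac{(1+\beta x)^2}{\sqrt N}.
\]
This map commutes with reflections. Also $\|Ju\|_2=1$ and $\cE(Ju)=b$, which is (i).

(ii) In the orthonormal Hermite basis, $Ju=(1+y,2\beta,\sqrt2y)/\sqrt N$. Differentiation gives
\[
\Big\|\frac{\dd Ju}{\dd\beta}\Big\|_2^2=\frac{4(1+3y^2)}{N^2},\qquad\Big(\frac{\dd\alpha}{\dd\beta}\Big)^2=\frac{4(1+2y+3y^2)^2}{N^2(1+y)(1+2y-y^2)}.
\]
The first quantity is at most the second, because
\[
(1+2y+3y^2)^2-(1+3y^2)(1+y)(1+2y-y^2)=y+6y^2+4y^3+6y^4+3y^5.
\]
So $J$ does not increase angles. It preserves norms, and (ii) follows from the law of cosines.

(iii) First let $s=\frac32$. We have $2(\E u^{3/2})^2=(1+2b)\sqrt{1-b}+(1-2b)^{3/2}$. After multiplication by $N^{3/2}$, the claim becomes
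\begin{equation}\label{eq:32}
2(\E|1+\beta G|^3)^2\leq(1+14y+11y^2)\sqrt{1+2y-y^2}+(1-2y-5y^2)^{3/2}.
\end{equation}
Use $\sqrt{1+2y-y^2}\geq1+y-y^2$, and $(1-z)^{3/2}\geq1-\frac32z+\frac38z^2$ for $z\in[0,1]$. The right-hand side of \eqref{eq:32} is then at least
\[
2(1+3y)^2+\tfrac92y^3-\tfrac{13}8y^4\geq2(1+3y)^2+4y^3.
\]
Since $(z-1)_+^3\leq z_+^6/64$, we have
\[
\E|1+\beta G|^3=1+3y+2\E(\beta G-1)_+^3\leq1+3y+\tfrac14y^3.
\]
So the left-hand side is at most $2(1+3y)^2+2y^3$, which proves \eqref{eq:32}.

Now let $\frac32<s<2$. By continuity we may assume that the two values of $u$ are positive and distinct. Choose a nonzero function
\[
P(z)=c_0+c_1z+c_2z^{3/2}+c_3z^s+c_4z^2
\]
which vanishes together with its derivative at both values. By Descartes' rule of signs for real exponents, the number of positive zeros, counted with multiplicity, is at most the number of sign changes of the coefficients. So the coefficients are nonzero and alternate in sign, and $P$ has exactly two double zeros and no others in $(0,\infty)$. Taking $c_0>0$, we get $P\geq0$, $c_1<0$, $c_2>0$ and $c_3<0$.

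Let $\sigma_r=\E(Ju)^r-\E u^r$. We know that $\sigma_2=0$ and $\sigma_{3/2}\leq0$. Also $\sigma_1=(1+y-\sqrt{1+2y-y^2})/\sqrt N\geq0$. Therefore
\[
0\leq\E P(Ju)-\E P(u)=c_1\sigma_1+c_2\sigma_{3/2}+c_3\sigma_s\leq c_3\sigma_s,
\]
and $\sigma_s\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nash} on the discrete cube]
Since $\cE(|g|)\leq\cE(g)$, we may assume that $g\geq0$. Note that $k\geq4$ means $s\geq\frac32$. Let $g_0=g$. Define $g_m$ on $\R^m\times\{-1,1\}^{n-m}$ by applying $J$ to $g_{m-1}$ in the $m$-th variable, with the other variables fixed. On this product space, let the energy be the sum of the squared $L_2$-norms of the $n$ partial derivatives, continuous or discrete.

Each $g_m$ is nonnegative, and it is even because $J$ commutes with reflections. It is locally Lipschitz because $J$ is a Lipschitz map into a finite-dimensional space of polynomials. By (i), the $m$-th step preserves the $L_2$-norm and the energy in direction $m$. By (ii), applied to differences and difference quotients, it does not increase the energy in any other direction. By (iii), it does not increase the $L_s$-norm. Thus $g_n\in H^1$ is even, with
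\[
\|g_n\|_2=\|g\|_2,\qquad\cE(g_n)\leq\cE(g),\qquad\|g_n\|_s\leq\|g\|_s.
\]
The Gaussian inequality \eqref{eq:nash} for $g_n$ implies \eqref{eq:nash} for $g$.
\end{proof}

\end{document}
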